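\documentclass[12pt]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[thm]{Remarks}
\newtheorem{claim}[thm]{Claim}
\newtheorem{setup}[thm]{Set-up}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\W}{{\mathbb W}}
\newcommand{\BS}{{\mathbb S}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\Hom}{{\mathcal H}om}
\newcommand{\END}{{\mathbb E}{\rm nd}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\title[Uniformization without Arakelov equalities]
{Morphisms to Hodge bundles and uniformization without Arakelov equalities}
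\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Let $(Y,S)$ be a smooth projective pair of log general type and $\W$ a variation of Hodge structures of weight two on $Y\setminus S$. We show that every non-zero morphism $\Omega^1_Y(\log S)\to W^{2,0}$ comes from a bounded symmetric domain which is a direct factor of the universal covering of $Y\setminus S$.

For families of Abelian varieties this yields the uniformization theorem of Viehweg and Zuo from a non-vanishing hypothesis alone. No Arakelov equality, discriminant condition, nefness or restriction on the rank is assumed. The Arakelov equality becomes part of the conclusion.
\end{abstract}
\maketitle
\tableofcontents
\renewcommand{\thethm}{\arabic{thm}}
\renewcommand{\theequation}{\arabic{equation}}

Throughout, $Y$ is a complex projective manifold of dimension $n$, and $U$ is the complement of a simple normal crossing divisor $S$, with universal covering $\tilde U$. Variations of Hodge structures on $U$ are complex and polarized, they have unipotent local monodromy around $S$, and their bidegrees $(p,q)$ satisfy $p,q\geq 0$. Their Hodge bundles are extended to $Y$ by means of the Deligne extension.

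For a variation $\V$ of weight one with Higgs bundle $(E^{1,0}\oplus E^{0,1},\theta)$, irreducible and non-unitary, the Arakelov inequality reads
\begin{equation}\label{ar}
\mu(\V):=\mu(E^{1,0})-\mu(E^{0,1})\leq \mu(\Omega^1_Y(\log S)).
\end{equation}
Viehweg and Zuo \cite[Theorem 1]{VZ} proved it for the factors of $R^1f_*\C$, where $f:V\to U$ is a family of Abelian varieties and $\omega_Y(S)$ is nef and ample with respect to $U$. Their main result \cite[Theorem 6]{VZ} concerns families for which $U\to\sA_g$ is generically finite and all factors satisfy (\ref{ar}) with equality. It says that $U$ is a Shimura variety, provided that $\Omega^1_Y(\log S)$ is nef, that certain discriminants vanish, and that $\tilde U$ has no symmetric factor of rank larger than one.

M\"oller, Viehweg and Zuo \cite{MVZ} allowed all ranks and replaced the discriminant by a condition on the length of the Higgs field. Costantini, Greb and Tamborini \cite{CGT} characterized ball quotients without the positivity assumptions when $U$ is compact or a surface, and Xu \cite{Xu} obtained related sharp inequalities. Each of these characterizations starts from an equality of slopes.

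The hypotheses of \cite{VZ} imply that a factor of $T_Y(-\log S)$ is a direct factor of $\Hom(E^{1,0},E^{0,1})$ (see \cite[4.2]{VZ}). In particular there is a non-zero morphism
$$
\Omega^1_Y(\log S)\longrightarrow E^{1,0}\otimes (E^{0,1})^\vee ,
$$
which runs opposite to the Kodaira-Spencer map. We will see that the existence of such a morphism is all one needs. It is not required to be related to $\theta$, and its target may be the top Hodge bundle of any variation of weight two.

\begin{setup}\label{setup}
The divisor $K=K_Y+S$ is big. Slopes are taken with respect to the movable intersection class $\langle K^{n-1}\rangle$ (see \cite{BFJ}), which equals $K^{n-1}$ if $K$ is nef.
\end{setup}

If $U$ carries a variation of Hodge structures with generically immersive period map, then $K$ is automatically big, for every choice of $Y$ \cite{BC}.

A bounded symmetric domain $M$ carries the \emph{adjoint variation} $\BS_M$, with fibre ${\rm Lie}({\rm Aut}(M))\otimes\C$. We place it in weight two, so that its $(2,0)$ part is $\Omega^1_M$.

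\begin{theorem}\label{main}
In the Set-up \ref{setup} let $\W$ be a variation of Hodge structures of weight two, and let
$$
\xi:\Omega^1_Y(\log S)\longrightarrow W^{2,0}
$$
be a morphism of generic rank $r>0$. Then:
\begin{enumerate}
\item[a.] There are decompositions $T_Y(-\log S)=T_1\oplus T'$ and $\tilde U=M\times M'$, where $M$ is a bounded symmetric domain of dimension $r$, such that $T_1$ and $T'$ lift to the tangent bundles of the two factors.
\item[b.] The variation on $U$ defined by $\BS_M$ is a direct factor $\W_1$ of $\W$, and $\xi$ is the projection to $T_1^\vee$ followed by an isomorphism $T_1^\vee\to W_1^{2,0}$.
\end{enumerate}
In particular ${\rm Hom}(\Omega^1_Y(\log S),W^{2,0})=0$ unless $\tilde U$ has a symmetric factor.
\end{theorem}

Over a curve this follows from a comparison of degrees. For $n>1$ that argument is not available. On a compact ball quotient, for example, $W^{2,0}$ can have slope $\frac{2n}{n+1}\,\mu(\Omega^1_Y)$. In weight one we obtain:

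\begin{theorem}\label{one}
In the Set-up \ref{setup} let $\V$ be an irreducible non-unitary variation of weight one. Then {\rm(\ref{ar})} holds. Consider the following conditions.
\begin{enumerate}
\item[a.] For some variation $\V'$ of weight one, with Hodge bundles $F^{1,0}$ and $F^{0,1}$, there is a non-zero morphism $\Omega^1_Y(\log S)\to E^{1,0}\otimes F^{1,0}$.
\item[b.] There are decompositions as in Theorem \ref{main}, a), such that the period map of $\V$ is the projection $\tilde U\to M$ followed by a totally geodesic embedding. The Higgs field vanishes on $T'$ and identifies $T_1$ with a direct factor of $\Hom(E^{1,0},E^{0,1})$.
\item[c.] $\mu(\V)=\mu(\Omega^1_Y(\log S))$.
\end{enumerate}
Then a) and b) are equivalent, and they imply c). If $K$ is nef and ample with respect to $U$, all three conditions are equivalent.
\end{theorem}

The main point is the implication from a) to b). It gives the following form of \cite[Theorem 6]{VZ}, with no positivity assumption on $(Y,S)$.

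\begin{corollary}\label{shimura}
Let $f:V\to U$ be a family of polarized Abelian varieties with unipotent local monodromy, such that $\varphi:U\to\sA_g$ is generically finite. Assume that
$$
{\rm Hom}\big(\Omega^1_Y(\log S)\otimes E^{0,1},E^{1,0}\big)\neq 0
$$
for each irreducible non-unitary sub-variation of $R^1f_*\C$. Then $\tilde U$ is a bounded symmetric domain, and the period map is a totally geodesic embedding into the Siegel space. If the family is rigid over all finite \'etale coverings of $U$, then $\varphi(U)$ is a Shimura subvariety.
\end{corollary}

\begin{remarks} \
\begin{enumerate}
\item[i.] By Theorem \ref{main}, $\tilde U$ is symmetric as soon as $\Omega^1_Y(\log S)$ is isomorphic to a subsheaf of some $W^{2,0}$. A special case is a splitting of the logarithmic tangent map to a locally symmetric variety. Such splittings were studied by M\"oller and Viehweg \cite{MV} for curves in $\sA_g$, and by Mok and Ng \cite{MN} for compact submanifolds which are characteristic or of large dimension.
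\item[ii.] Theorem \ref{main} fails without bigness, as a constant variation on an Abelian variety shows. Part b) fails in weight three. To see this, let $L$ be an odd theta characteristic on a curve of genus at least two. The third symmetric power of the corresponding uniformizing variation is irreducible, and a section of $L$ maps $\Omega^1_Y$ to its top Hodge bundle $L^3$.
\item[iii.] In Theorem \ref{one} some positivity is needed to pass from c) to b). Blowing up a point of a compact two dimensional ball quotient preserves c) and destroys b).
\end{enumerate}
\end{remarks}

The new tool is a sharp Schwarz lemma for the middle Hodge bundle of a variation of weight two, based on the computation in Section \ref{sw}. Section \ref{ke} provides a K\"ahler-Einstein metric for which it holds. In Section \ref{bo} we combine it with two Bochner formulae and find that $\xi$ is parallel. Theorem \ref{main} is proved in Section \ref{un}, and the results in weight one in Section \ref{wo}.

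The maximum principle is used as in Yau's Schwarz lemma \cite{Y}. Over a disc, sharp bounds for the Higgs field are given in \cite[Section 4]{HLZ}. The differential geometric approach to Arakelov inequalities in higher dimension goes back to Eyssidieux \cite{Ey}. We do not use the quasi-projective version of Yau's uniformization theorem, on which \cite{VZ} and \cite{MVZ} rely and whose proof has been questioned (see the introduction of \cite{CGT}).\vspace{.2cm}

{\bf Notations.} We write $T=T_Y(-\log S)$ and $dd^c=i\partial\bar\partial$, and we suppress powers of $2\pi$ when comparing integrals with intersection numbers. For an effective $\Q$-divisor $D$ we put $\ell_D=\log\|s_D\|^2$, where the smooth metric is chosen such that $\ell_D\leq-1$. Outside of $D$ the form $-dd^c\ell_D$ agrees with a smooth representative of the class of $D$. We write $y=-\ell_S$. The letters $c$ and $C$ denote positive constants which may change from line to line.

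\section{A Schwarz lemma in weight two}\label{sw}
\renewcommand{\thethm}{\arabic{section}.\arabic{thm}}
\renewcommand{\theequation}{\arabic{section}.\arabic{equation}}

Let $\W$ be a variation of Hodge structures with Higgs bundle $(W,\theta)$. We write $|\ |$ for the Hodge metric and $|\ |_0$ for smooth metrics on bundles over $Y$. Two standard facts will be used. First, $\theta$ is bounded with respect to a metric of Poincar\'e type on $U$ \cite{Sch}. Secondly,
\begin{equation}\label{norm}
c\,y^{-q}\,|v|_0^2\ \leq\ |v|^2\ \leq\ C\,y^{p}\,|v|_0^2\qquad\mbox{for }v\in W^{p,q}.
\end{equation}
This is contained in the norm estimates of \cite[Theorem 5.21]{CKS}, formulated for Higgs bundles in \cite{Mz}. Indeed, let $S$ be given locally by $z_1\cdots z_s=0$, and put $y_j=-\log|z_j|$ and $y_{s+1}=1$. On the region $y_1\geq\cdots\geq y_s\geq 1$ the Hodge metric on $W^{p,q}$ is equivalent, in a suitable frame, to a diagonal metric with entries $\prod_j(y_j/y_{j+1})^{l_j}$. Here each $p+q+l_j$ is a weight occurring in ${\rm gr}_F^p$ of a limit mixed Hodge structure, so $-q\leq l_j\leq p$.

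By (\ref{norm}), a holomorphic section of $W$ of bounded Hodge norm over a dense Zariski open subset of $U$ extends to $Y$.

Let $\omega$ be a K\"ahler metric on an open subset of $U$, and put $\Delta=\tr_\omega dd^c$. We write $\nabla$ for all connections induced by the Chern connections of $\omega$ and of the Hodge metric. Unless stated otherwise, indices refer to a unitary frame $e_1,\ldots,e_n$ of $T$. The flat connection of $\W$ is $\nabla+\theta+\theta^*$, so
\begin{equation}\label{curv}
[\theta_i,\theta_k]=0\qquad\mbox{and}\qquad R_{i\bar k}=[\theta_k^*,\theta_i],
\end{equation}
where $R$ is the curvature of $\nabla$. A holomorphic section $s$ of a Hermitian bundle satisfies
\begin{equation}\label{boch}
\Delta|s|^2=|\nabla s|^2-\sum_k\langle R_{k\bar k}s,s\rangle .
\end{equation}
Put $\Xi=\sum_k[\theta_k^*,\theta_k]$ and $\square=\sum_k(\nabla_k\nabla_{\bar k}+\nabla_{\bar k}\nabla_k)$. Choose the frame such that $\Ric\omega$ is diagonal, with eigenvalues $\rho_i$. Since $\theta$ is holomorphic, $\square\theta=-\sum_kR_{k\bar k}\theta$. This means that
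\begin{equation}\label{box}
(\square\theta)_i=-[\Xi,\theta_i]+\rho_i\theta_i,\qquad
(\square\theta^*)_i=[\Xi,\theta_i^*]+\rho_i\theta_i^* .
\end{equation}

\begin{proposition}\label{schwarz}
Assume that $\W$ has weight two and that $\Ric\omega\geq-\omega$. Let $\Lambda$ be the largest eigenvalue of the Hermitian form $|\theta v|^2+|\theta^*v|^2$ on $W^{1,1}$. Then, on the set where $\Lambda>0$ and in the sense of distributions,
$$
\Delta\log\Lambda\geq\tfrac12\Lambda-1 .
$$
\end{proposition}
\begin{proof}
Let $v$ be a unit eigenvector for $\Lambda$ at a point $x$, and extend it by parallel transport along the geodesics through $x$. Then $\nabla v$ and $\square v$ vanish at $x$. The smooth function $Q=|\theta v|^2+|\theta^*v|^2$ satisfies $Q\leq\Lambda$, with equality at $x$. So it suffices to prove the inequality for $Q$ at $x$.

Put $a=\sum\theta_i^*\theta_iv$ and $b=\sum\theta_i\theta_i^*v$. Then $a+b=\Lambda v$ and $a-b=\Xi v$. With
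$$
\Gamma=\sum_k\big(|(\nabla_k\theta)v|^2+|(\nabla_{\bar k}\theta^*)v|^2\big)
$$
the Cauchy-Schwarz inequality gives $|\partial Q|^2\leq Q\,\Gamma$. Moreover
$$
\Delta Q=\Gamma+\re\langle(\square\theta)v,\theta v\rangle+\re\langle(\square\theta^*)v,\theta^*v\rangle .
$$
Since the weight is two, $\theta_k\theta_iv=0$ and $\theta_k^*\theta_i^*v=0$. Hence (\ref{box}) yields
\begin{align*}
\re\langle(\square\theta)v,\theta v\rangle&\geq\sum_{i,k}|\theta_k^*\theta_iv|^2+\re\langle a-b,a\rangle-|\theta v|^2,\\
\re\langle(\square\theta^*)v,\theta^*v\rangle&\geq\sum_{i,k}|\theta_i\theta_k^*v|^2-\re\langle a-b,b\rangle-|\theta^*v|^2 .
\end{align*}
The $\theta_i$ commute, so
$$
\sum_{i,k}\langle\theta_k^*\theta_iv,\theta_i\theta_k^*v\rangle
=\sum_{i,k}\langle\theta_iv,\theta_i\theta_k\theta_k^*v\rangle=\langle a,b\rangle .
$$
The two sums of squares therefore add up to at least $2\re\langle a,b\rangle$, and
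$$
\Delta Q-\Gamma\geq 2\re\langle a,b\rangle+|a-b|^2-\Lambda=|a|^2+|b|^2-\Lambda\geq\tfrac12\Lambda^2-\Lambda .
$$
Dividing by $Q(x)=\Lambda$ gives the assertion.
\end{proof}

\section{K\"ahler-Einstein metrics on pairs of log general type}\label{ke}

Singular K\"ahler-Einstein metrics on log canonical pairs were constructed in \cite{BG}, and no novelty is claimed for the metric below. We go through its construction because we need a maximum principle, although the metric is in general incomplete. The barrier functions follow Tsuji \cite{Ts}, and the treatment of exceptional divisors is modelled on Enoki \cite{En}.

Let $\Sigma=\sum\Sigma_i$ be a simple normal crossing divisor on a projective manifold $X$, and put $\lambda_\Sigma=\sum\log\ell_{\Sigma_i}^2$. If $\alpha'$ is a K\"ahler form and the $\ell_{\Sigma_i}$ are sufficiently negative, then $\omega_\Sigma=\alpha'-dd^c\lambda_\Sigma$ is a metric of Poincar\'e type on $X\setminus\Sigma$. It has bounded curvature and finite volume. Call a function \emph{regular} if it is bounded together with all its covariant derivatives for $\omega_\Sigma$. If $dV_\Sigma$ is the volume form defined by a smooth metric on $\omega_X(\Sigma)$, then
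\begin{equation}\label{vol}
\omega_\Sigma^n=e^{-\lambda_\Sigma-w}\,dV_\Sigma\qquad\mbox{with $w$ regular.}
\end{equation}
For a smooth closed $(1,1)$-form $\alpha$ in an ample class one has (see \cite{CY}, \cite{Ko}):
\begin{enumerate}
\item[(P1)] For some regular $w'$ the form $\alpha+dd^c(w'-\lambda_\Sigma)$ is a metric equivalent to $\omega_\Sigma$.
\item[(P2)] For each regular $g$ there is a bounded smooth $\phi$ such that $\alpha+dd^c(\phi-\lambda_\Sigma)$ is a metric equivalent to $\omega_\Sigma$, with volume form $e^{\phi+g}\omega_\Sigma^n$.
\end{enumerate}

By Kodaira's lemma $K\sim_\Q A+B$, where $A$ is ample and $B\neq0$ is effective, with support containing $S$. We fix a K\"ahler form $\omega_A$ in the class of $A$, the metric $\omega_S=\omega_A-dd^c\lambda_S$, and the open set $U^\circ=Y\setminus{\rm Supp}(B)$.

\begin{proposition}\label{metric}
There is a K\"ahler metric $\omega$ on $U^\circ$ with $\Ric\omega=-\omega$ and with the following properties.
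\begin{enumerate}
\item[a.] If $B'$ is an effective $\Q$-divisor with $K-B'$ ample, then
$$
c\,e^{\ell_{B'}}\omega_S^n\leq\omega^n\leq C\omega_S^n .
$$
\item[b.] There is a smooth function $t\geq4$ on $U^\circ$ with $t\geq-c\,\ell_B$ and $dd^ct\leq\omega-\frac12\omega_S$.
\item[c.] For each variation $\W$ of weight two on $U$,
$$
|\theta v|^2+|\theta^*v|^2\leq2|v|^2\qquad\mbox{for all }v\in W^{1,1}.
$$
\item[d.] $\int\omega^n=K.\langle K^{n-1}\rangle$. For each variation of weight one,
$$
\int|\theta|^2\omega^n=n\,c_1(E^{1,0}).\langle K^{n-1}\rangle .
$$
\end{enumerate}
\end{proposition}

All integrals are taken over $U^\circ$, and ``$v\to-\infty$'' refers to the boundary of $U^\circ$. We need two lemmas.

\begin{lemma}\label{stokes}
Let $\Theta$ be a smooth closed positive $(n-1,n-1)$-form on $U^\circ$, and let $v$ be locally Lipschitz with $v\to-\infty$. Assume that $dd^cv\wedge\Theta\geq m_+-m_-$ for positive measures $m_\pm$, with $m_-$ finite. Then $m_+(U^\circ)\leq m_-(U^\circ)$. If $v\leq-1$, one also has, for all $\epsilon>0$,
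$$
\epsilon\int|v|^{-1-\epsilon}\,i\partial v\wedge\bar\partial v\wedge\Theta\leq m_-(U^\circ).
$$
\end{lemma}
\begin{proof}
We may assume that $v\leq-1$. For $\eta>0$ the function $\chi=\max\{|v|^{-\epsilon}-\eta,0\}$ has compact support and is at most one. Integration by parts gives
$$
\int\chi\,dm_++\epsilon\int_{\{\chi>0\}}|v|^{-1-\epsilon}\,i\partial v\wedge\bar\partial v\wedge\Theta\leq m_-(U^\circ).
$$
Let $\eta\to0$, and for the first assertion let $\epsilon\to0$ afterwards.
\end{proof}

Consider $(X,\Sigma)$ as above, with a birational morphism $X\to Y$ which is an isomorphism over $U^\circ$, and with $\Sigma\cap U^\circ=\emptyset$. For a K\"ahler metric $\omega$ on $U^\circ$ put $\tau=\tr_\omega\omega_\Sigma$. We call $\omega$ \emph{admissible} for $\omega_\Sigma$ if every locally Lipschitz subharmonic function $v$ on $U^\circ$ with $v\leq C\log(2+\tau)$ is harmonic.

Such a metric satisfies a maximum principle. Assume that $v$ has this growth and that $\Delta v\geq\Phi(v)$ on $\{v>a\}$, with $\Phi$ continuous and positive on $(a,\infty)$. Then $v\leq a$, as one sees by applying the definition to $\max\{v,a'\}$ for $a'>a$.

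\begin{lemma}\label{est}
Let $\omega=\beta+dd^c\phi$ be admissible for $\omega_\Sigma$, with $\omega^n=e^{\phi+g}\omega_\Sigma^n$, and assume that $\phi+g+\epsilon\ell_B\to-\infty$ for all $\epsilon>0$. Let $\psi$ be smooth on $U^\circ$, except possibly for logarithmic poles along a divisor, and assume that
$$
\pm\beta\leq C_0\omega_\Sigma,\quad g,\psi\leq C_0,\quad dd^cg\geq-C_0\omega_\Sigma,\quad\beta+dd^c\psi\geq C_0^{-1}\omega_\Sigma .
$$
Then, with constants depending only on $C_0$, $\omega_\Sigma$ and $\ell_B$,
$$
\psi-C\leq\phi\leq C-g\qquad\mbox{and}\qquad\log\tau\leq C+C'(\phi-\psi)-g .
$$
\end{lemma}
\begin{proof}
Let $\epsilon\leq 1$. At a maximum of $\phi+g+\epsilon\ell_B$ one has $\omega\leq C\omega_\Sigma$, hence $\phi+g\leq C$. Letting $\epsilon\to0$ gives this bound everywhere.

Put $v=\psi-\phi$. Then $\Delta v\geq C_0^{-1}\tau-n$, and the inequality between arithmetic and geometric means gives $\tau\geq ne^{-(\phi+g)/n}\geq ce^{v/n}$. By the maximum principle $v\leq C$.

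Finally,
$$
\Ric\omega=\Ric\omega_\Sigma+\beta-\omega-dd^cg\geq-\omega-(dd^cg+C\omega_\Sigma),
$$
where the form in brackets is positive. Since $\omega_\Sigma$ has bounded curvature, the Chern-Lu inequality gives $\Delta(\log\tau+g)\geq-1-C\tau$. For $C'$ large, $v'=\log\tau+g+C'v$ therefore satisfies $\Delta v'\geq\tau-C$ and $v'\leq\log\tau+C$. Again the maximum principle bounds $v'$.
\end{proof}

Suppose that in a family of such metrics $C_0$ is fixed, $\beta$ and $g$ are bounded in $C^\infty_{\rm loc}(U^\circ)$, and $\psi$ is locally uniformly bounded. By Lemma \ref{est} the metrics are then locally uniformly equivalent to $\omega_\Sigma$. By the Evans-Krylov and Schauder estimates the potentials $\phi$ form a relatively compact subset of $C^\infty_{\rm loc}(U^\circ)$.

\begin{proof}[Proof of Proposition \ref{metric}]
Fix a rational number $\delta\in(0,1)$. The divisor $S+\delta A$ is $\Q$-linearly equivalent to a klt boundary. So by \cite{BCHM} the big divisor $K+\delta A$ has an ample model $Y\dashrightarrow Z$, which is a birational contraction. Its inverse is an open immersion on an open set $Z_0\subset Z$ which contains $U^\circ$ and whose complement has codimension at least two.

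By blowing up centres over $Z\setminus Z_0$ we obtain a manifold $X$ with morphisms $\sigma:X\to Y$ and $\nu:X\to Z$, such that $\Sigma=\sigma^{-1}(S)\cup\nu^{-1}(Z\setminus Z_0)$ is a simple normal crossing divisor. One has $\sigma^*(K+\delta A)=P+N$, where $P$ is the pullback of an ample $\Q$-divisor on $Z$, and $N$ is effective and $\nu$-exceptional. There is an effective $\Q$-divisor $F$ with support $\nu^{-1}(Z\setminus Z_0)$ such that $P-F$ is ample. It satisfies $F.P^{n-1}=0$. The divisor
$$
G=(K_X+\Sigma-\sigma^*K)+N
$$
is a sum of two effective divisors supported in $F$.

\begin{claim}\label{twisted}
There is a K\"ahler metric $\omega_\delta$ on $U^\circ$, admissible for $\omega_S$, with $\Ric\omega_\delta=-\omega_\delta+\delta\omega_A$ and $\omega_\delta^n\leq C_\delta\,dV_S$. It satisfies $\int\omega_\delta^n=P^n$. For each variation of weight one, the Hodge curvature form $\gamma$ of $\det E^{1,0}$ satisfies $\int\gamma\wedge\omega_\delta^{n-1}=\sigma^*c_1(E^{1,0}).P^{n-1}$.
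\end{claim}
\begin{proof}
Constants may depend on $\delta$ in this proof. Choose a semi-positive form $\alpha$ in the class of $P$ and a K\"ahler form $\alpha'$ in the class of $P-F$. Put
$$
\omega_\Sigma=\alpha'-dd^c\lambda_\Sigma,\qquad\beta_\eta=(1-\eta)\alpha+\eta\alpha'-dd^c\lambda_\Sigma .
$$
We can choose $\ell_F$ and $\ell_G$ such that on $U^\circ$
$$
dd^c\ell_F=\alpha'-\alpha,\qquad dd^c\log(e^{\ell_G}dV_\Sigma)=\alpha-\delta\omega_A .
$$
With $w$ as in (\ref{vol}) and with $mG$ integral, let $g_\eta=w+\frac1m\log(e^{m\ell_G}+\eta)$. For $0<\eta<1$, (P2) provides metrics $\beta_\eta+dd^c\phi_\eta$ with volume form $e^{\phi_\eta+g_\eta}\omega_\Sigma^n$. They are admissible. In fact $\tau$ is bounded, and for a subharmonic $v$ bounded from above, Lemma \ref{stokes} applied to $v+\epsilon\ell_B$ shows that $\Delta v$ has total mass $O(\epsilon)$.

Let $\eta<\epsilon\leq1$. By (P1) there is a regular $w_\epsilon$ such that $\beta_\epsilon+dd^cw_\epsilon$ is equivalent to $\omega_\Sigma$. So Lemma \ref{est} applies with $\psi=(\epsilon-\eta)\ell_F+w_\epsilon$, uniformly in $\eta$. Along a sequence $\eta\to0$ we obtain a smooth limit $\phi$ and a metric
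$$
\omega_\delta=\alpha+dd^c(\phi-\lambda_\Sigma)\qquad\mbox{with}\qquad
\omega_\delta^n=e^{\phi-\lambda_\Sigma+\ell_G}dV_\Sigma .
$$
It has the required Ricci form, and
\begin{equation}\label{bounds}
\phi\geq\epsilon\ell_F-C_\epsilon,\qquad\log\tr_{\omega_\delta}\omega_\Sigma\leq-C\ell_F .
\end{equation}
The functions $\phi_\eta-\lambda_\Sigma$ extend to $(\alpha+\alpha')$-plurisubharmonic functions on $X$, and they converge on $U^\circ$. Hence they are uniformly bounded from above, and $\phi-\lambda_\Sigma\leq C$. Since $G\geq K_X+\Sigma-\sigma^*K$, this gives $\omega_\delta^n\leq C\,dV_S$.

Together with (\ref{bounds}) it also gives $\pm(\phi-\lambda_\Sigma)+\epsilon\ell_B\to-\infty$ for all $\epsilon>0$. Lemma \ref{stokes}, applied to both functions, shows that $\int\omega_\delta\wedge\Theta=\int\alpha\wedge\Theta$ whenever $\int\alpha'\wedge\Theta<\infty$. Replacing one factor at a time, we find that $\int\omega_\delta^n=P^n$ and that
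\begin{equation}\label{mass}
\int\gamma\wedge\omega_\delta^{n-1}=\int\gamma\wedge\alpha^{n-1}
\end{equation}
for all smooth closed semi-positive $(1,1)$-forms $\gamma$ on $U^\circ$ of finite mass. The Hodge curvature form is one of them, and by (\ref{norm}) it represents $\sigma^*c_1(E^{1,0})$ as a current on $X$.

It remains to check admissibility. Since $\sigma^*\omega_S\leq C\omega_\Sigma$, the subharmonic functions in question satisfy $v\leq-C\ell_F$, by (\ref{bounds}). Apply Lemma \ref{stokes} to $v+C\ell_F+\epsilon\ell_B$ and let $\epsilon\to0$. Using (\ref{mass}) one gets
$$
\int dd^cv\wedge\omega_\delta^{n-1}\leq C\int(\alpha-\alpha')\wedge\omega_\delta^{n-1}=C\,F.P^{n-1}=0 .
$$
So $v$ is harmonic.
\end{proof}

We now apply Lemma \ref{est} to $\omega_\delta$ on $(Y,S)$, with
$$
\phi=\log(\omega_\delta^n/\omega_S^n)\leq\lambda_S+C_\delta,\qquad\beta=\delta\omega_A-\Ric\omega_S,\qquad g=0 .
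$$
If $K-B'$ is ample, (P1) and (\ref{vol}) give a function $\psi=\ell_{B'}+w'$, with $w'$ regular, such that $-\Ric\omega_S+dd^c\psi$ is equivalent to $\omega_S$. For $B'=B$ we can arrange that this form equals $\omega_S$, and we then write $\psi_B$.

The constants are now independent of $\delta$. So along a sequence $\delta\to0$ the $\omega_\delta$ converge in $C^\infty_{\rm loc}(U^\circ)$ to a K\"ahler-Einstein metric $\omega$ satisfying a). For b) take
$$
t=\log(\omega^n/\omega_S^n)-\psi_B-c\,\ell_B+C,
$$
with $c$ small and $C$ large.

As $\theta$ is bounded for $\omega_S$, the eigenvalue $\Lambda$ formed with $\omega_\delta$ is at most $C\tr_{\omega_\delta}\omega_S$. Proposition \ref{schwarz} and the maximum principle give $\Lambda\leq2$, and c) follows in the limit.

For a variation $\V$ of weight one, apply $\Lambda\leq 2$ to $\END(\V)$, placed in weight two, and to the projection onto $E^{1,0}$. This bounds $|\theta|^2_{\omega_\delta}$ uniformly in $\delta$. Moreover $|\theta|^2_{\omega_\delta}\omega_\delta^n=n\gamma\wedge\omega_\delta^{n-1}$ and $\omega_\delta^n\leq C\omega_S^n$. The classes $\sigma_*P^{n-1}=\langle(K+\delta A)^{n-1}\rangle$ converge to $\langle K^{n-1}\rangle$ \cite{BFJ}, and $P^n=(K+\delta A).\sigma_*P^{n-1}$. So d) follows from Claim \ref{twisted} by dominated convergence.
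\end{proof}

\section{Two Bochner formulae}\label{bo}

From now on $\omega$ and $t$ are as in Proposition \ref{metric}. We regard the morphism in Theorem \ref{main} as a section $\xi=\sum e_i\otimes\xi^i$ of $T\otimes W^{2,0}$. Contraction with the Higgs field gives
$$
h=\sum_i\theta_i\xi^i\ \in\ H^0(Y,W^{1,1}).
$$

\begin{proposition}\label{parallel}
On $U^\circ$ one has $\nabla h=0$ and $\xi^k=\theta_k^*h$ for all $k$.
\end{proposition}

The first formula compares $\xi$ with $h$, and the second one compares $\theta^*h$ with $h$. Since $h$ is not known to be square integrable, we use the weights $t^{-\epsilon}$. By (\ref{norm}) and Proposition \ref{metric}, b), one has $|h|^2\leq Cy\leq Ct$. Hence for $0<\epsilon\leq1$
\begin{equation}\label{finite}
\int t^{-\epsilon}|h|^2\omega^n\leq C\int y^{1-\epsilon}\omega_S^n<\infty .
\end{equation}
In the next two lemmas $C$ is independent of $\epsilon\in(0,1]$.

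\begin{lemma}\label{first}
$\displaystyle\int t^{-\epsilon}|\xi|^2\omega^n\leq\int t^{-\epsilon}|h|^2\omega^n+C\epsilon$.
\end{lemma}
\begin{proof}
We use Nakano's identity for vector fields. Let $dm$ be a volume form on $U^\circ$, with density $e^\kappa$ in local holomorphic coordinates. In these coordinates put $\dv\xi=\sum_i(\nabla_i\xi^i+\kappa_i\xi^i)$. This is a well defined section of $W^{2,0}$. On $W^{2,0}$ one has $R_{i\bar k}=\theta_k^*\theta_i$, so
\begin{equation}\label{div}
\nabla_{\bar k}\dv\xi=\sum_i\kappa_{i\bar k}\xi^i-\theta_k^*h .
\end{equation}
Let $\chi$ be a real test function on $U^\circ$. Pairing (\ref{div}) with $\chi^2\xi^k$ and integrating by parts, we get
\begin{align*}
\int\chi^2\Big(\sum_{i,k}\kappa_{i\bar k}\langle\xi^i,\xi^k\rangle-|h|^2\Big)dm
&=-\int\big(\chi^2|\dv\xi|^2+2\chi\langle\dv\xi,\xi(\partial\chi)\rangle\big)dm\\
&\leq\int|\xi(\partial\chi)|^2dm .
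\end{align*}
Take $dm=t^{-\epsilon}e^{-\eta t}\omega^n$ with $0<\eta<\frac12$. Then $dd^c\kappa\geq(1-\epsilon/t-\eta)\omega$, and
$$
\int\chi^2\Big(1-\frac\epsilon t-\eta\Big)|\xi|^2dm\leq\int\chi^2|h|^2dm+\int|\xi(\partial\chi)|^2dm .
$$
One has $dm\leq Ce^{-c\eta y}\omega_S^n$. In particular $dm$ has locally bounded density on $U$. Since divisors have capacity zero, the last inequality remains true for test functions $\chi$ on $U$.

Choose $\chi=\chi_0(y/k)$, where $\chi_0$ has compact support and equals one near the origin. The form $\partial y$ is a smooth section of $\Omega^1_Y(\log S)$, so $|\xi(\partial\chi)|^2\leq Cy^2/k^2$ by (\ref{norm}). The last integral therefore tends to zero for $k\to\infty$. Letting $\eta\to0$ afterwards, we obtain
$$
\int\Big(1-\frac\epsilon t\Big)t^{-\epsilon}|\xi|^2\omega^n\leq\int t^{-\epsilon}|h|^2\omega^n .
$$
The case $\epsilon=1$ shows that $\int t^{-1}|\xi|^2\omega^n$ is finite, and the lemma holds with this constant.
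\end{proof}

\begin{lemma}\label{second}
$\displaystyle\int t^{-\epsilon}\big(\tfrac14|\nabla h|^2+|\theta^*h|^2\big)\omega^n\leq\int t^{-\epsilon}|h|^2\omega^n+C\epsilon$.
\end{lemma}
\begin{proof}
By (\ref{boch}) and Proposition \ref{metric}, c),
$$
\Delta|h|^2=|\nabla h|^2+|\theta^*h|^2-|\theta h|^2\geq|\nabla h|^2+2|\theta^*h|^2-2|h|^2 .
$$
For a Lipschitz function $\chi$ with compact support in $U^\circ$, integration by parts gives
$$
\int\chi^2\Delta|h|^2\,\omega^n\leq\int\big(\tfrac12\chi^2|\nabla h|^2+2|h|^2|\partial\chi|^2\big)\omega^n .
$$
Take $\chi=\max\{t^{-\epsilon/2}-\eta,0\}$. Using $|h|^2\leq Ct$, and Lemma \ref{stokes} for $v=-t$, we find
$$
\int|h|^2|\partial\chi|^2\omega^n\leq C\epsilon^2\int t^{-1-\epsilon}|\partial t|^2\omega^n\leq C\epsilon .
$$
Combine the three inequalities and let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{parallel}]
By the definition of $h$ one has $\sum_k\langle\xi^k,\theta_k^*h\rangle=|h|^2$. Hence
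$$
\sum_k|\xi^k-\theta_k^*h|^2=|\xi|^2+|\theta^*h|^2-2|h|^2 .
$$
In view of (\ref{finite}), the sum of the inequalities in Lemmas \ref{first} and \ref{second} reads
$$
\int t^{-\epsilon}\Big(\tfrac14|\nabla h|^2+\sum_k|\xi^k-\theta_k^*h|^2\Big)\omega^n\leq C\epsilon .
$$
Letting $\epsilon\to0$ shows that the expression in brackets vanishes.
\end{proof}

\section{The symmetric factor of $\tilde U$}\label{un}

Besides $\xi$ and $h$, we consider the holomorphic tensors $j$ and $u$ on $Y$ with components
$$
j_i=\theta_ih\in W^{0,2},\qquad u_i^k=\theta_i\xi^k\in W^{1,1}.
$$

\begin{lemma}\label{tensors}
On $U^\circ$ the tensors $\xi$, $u$ and $j$ are parallel, and
\begin{gather}
u_i^k=\theta_k^*j_i,\qquad\theta_lu_i^k=-j(R_{l\bar k}e_i),\label{rel}\\
\langle j_i,j_k\rangle=\langle\xi^k,\xi^i\rangle,\qquad
\langle u_i^k,u_m^l\rangle=-\langle j(R_{l\bar k}e_i),j_m\rangle .\label{gram}
\end{gather}
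\end{lemma}
\begin{proof}
Since $\nabla^{1,0}\theta^*=0$ and $\nabla h=0$, the holomorphic tensor $\xi=\theta^*h$ is parallel. The equation $R_{i\bar k}h=0$ says that $\theta_k^*j_i=u_i^k$. Pairing this with $h$ gives the first equation in (\ref{gram}). In particular $|j|^2=|\xi|^2$ is constant.

As $\Ric\omega=-\omega$, formula (\ref{boch}) applied to $\xi$ and to $j$ gives
$$
0=|\xi|^2-|u|^2,\qquad0=|\nabla j|^2-|j|^2+|u|^2 .
$$
So $j$ is parallel, and the same then holds for the holomorphic tensor $u=\theta^*j$. On $W^{0,2}$ one has $R_{l\bar k}=-\theta_l\theta_k^*$. Since $j$ commutes with the curvature, this gives the two remaining equations.
\end{proof}

\begin{claim}\label{sub}
The vectors $\xi^k$, $u_i^k$ and $j_i$ span the Hodge bundles of a direct factor $\W_1$ of $\W$.
\end{claim}
\begin{proof}
They span parallel subbundles $W_1^{2,0}$, $W_1^{1,1}$ and $W_1^{0,2}$ over $U^\circ$. By (\ref{rel}) and by the equation $\theta_l^*u_i^k=R_{i\bar l}\xi^k$, their sum is invariant under $\theta$ and $\theta^*$. So it is a sub-variation over $U^\circ$. It extends to $U$, since $\pi_1(U^\circ)\to\pi_1(U)$ is surjective. Its orthogonal complement for the polarization is a complementary sub-variation.
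\end{proof}

The Hodge bundles of $\W_1$ are direct factors of those of $\W$ over all of $Y$. We thus have morphisms
$$
(W_1^{2,0})^\vee\xrightarrow{\ \xi^\vee\ }T\xrightarrow{\ j\ }W_1^{0,2}
$$
on $Y$. Put $T_1={\rm Im}(\xi^\vee)$ and $T'={\rm Ker}(j)$.

\begin{claim}\label{split}
The composite $j\circ\xi^\vee$ is an isomorphism on $Y$. Hence $T=T_1\oplus T'$, and $T_1\cong(W_1^{2,0})^\vee\cong W_1^{0,2}$.
\end{claim}
\begin{proof}
Over $U^\circ$ the first equation in (\ref{gram}) shows that $T_1$ is the orthogonal complement of $T'$. So $j\circ\xi^\vee$ is an isomorphism over $U^\circ$, and it is parallel for the Hodge metrics. Its inverse has constant Hodge norm, and therefore extends to $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The subbundles $T_1$ and $T'$ are parallel over $U^\circ$, hence integrable over $U$. Locally on $U^\circ$ the metric is a product $\omega=\omega_1+\omega'$. By the second equation in (\ref{gram}), the curvature tensor of the first factor is parallel.

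Through $j$, the form $\omega_1$ defines a Hermitian metric on $W_1^{0,2}$ which differs from the Hodge metric by a parallel automorphism. So $\omega_1$ extends to a smooth closed semi-positive form on $U$ with kernel $T'$. By (\ref{norm}) and Claim \ref{split},
\begin{equation}\label{complete}
|v|_{\omega_1}\geq c\,|j(v)|\geq c\,y^{-1}|v|_0\qquad\mbox{for }v\in T_1 .
\end{equation}

On the local leaf spaces of $T'$ the form $\omega_1$ induces locally symmetric K\"ahler metrics with $\Ric\omega_1=-\omega_1$. They are locally holomorphically isometric to a fixed bounded symmetric domain $M$ of dimension $r$, with its K\"ahler-Einstein metric $\omega_M$. Local isometries of $M$ extend to global ones. Hence there is an equivariant holomorphic submersion $p:\tilde U\to M$ with $p^*\omega_M=\omega_1$.

The Hermitian metric $y^{-1}|\ |_0$ on $U$ is complete, since $\log y$ is a proper function with bounded differential. By (\ref{complete}), every smooth compact path in $M$ can therefore be lifted to a path tangent to $T_1$, starting at any point over its origin. Since $T_1$ is integrable and $M$ is simply connected, each leaf of $T_1$ maps isomorphically onto $M$. So $\tilde U=M\times M'$, where $M'$ is a fibre of $p$. This proves a).

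For b) it remains to identify $\W_1$ with $\BS_M$, and it suffices to do so over $U^\circ$. By (\ref{rel}) and (\ref{gram}), the bundle $W_1$, together with its metric, its connection and its Higgs field, is determined by $\omega$ and by the parallel Hermitian form $\langle\xi^k,\xi^i\rangle$.

Choose a parallel isomorphism $\xi_0$ from $T_1^\vee$ to the $(2,0)$ part of $\BS_M$ which induces the same Hermitian form. The Higgs field of $\BS_M$ is parallel, and so is its contraction $h_0$ with $\xi_0$. Formula (\ref{div}) for $dm=\omega^n$ gives $\xi_0=\theta^*h_0$. Hence Lemma \ref{tensors} applies to $\xi_0$ as well, and the sub-variation of $\BS_M$ generated by $\xi_0$ is isomorphic to $\W_1$. This sub-variation is all of $\BS_M$, because $[\mathfrak p^+,\mathfrak p^-]=\mathfrak k_\C$ in the Cartan decomposition of ${\rm Lie}({\rm Aut}(M))\otimes\C$.
\end{proof}

\section{Variations of weight one and Shimura varieties}\label{wo}

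Let $\V$ be irreducible and non-unitary of weight one, and let $r'$ and $r''$ be the ranks of $E^{1,0}$ and $E^{0,1}$. Let $H$ be the trace free part of the projection onto $E^{1,0}$. Then
$$
[H,\theta]=-\theta,\qquad\langle\Xi,H\rangle=|\theta|^2,\qquad|H|^2=\frac{r'r''}{r'+r''} .
$$

\begin{lemma}\label{equality}
The inequality {\rm(\ref{ar})} holds. It is an equality if and only if $\theta$ is parallel on $U^\circ$, and in this case $\Xi=H$.
\end{lemma}
\begin{proof}
Proposition \ref{metric}, c), applied to the section $H$ of $\END(\V)$, says that $|\theta|^2\leq|H|^2$. Since $c_1(E^{0,1})=-c_1(E^{1,0})$, part d) gives
$$
\int\big(|H|^2-|\theta|^2\big)\omega^n=n|H|^2\big(\mu(\Omega^1_Y(\log S))-\mu(\V)\big).
$$
So (\ref{ar}) holds, with equality if and only if $|\theta|^2=|H|^2$ everywhere. By (\ref{boch}),
$$
\Delta|\theta|^2=|\nabla\theta|^2+|\Xi|^2-|\theta|^2=|\nabla\theta|^2+|\Xi-H|^2+|\theta|^2-|H|^2 .
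$$
Hence equality in (\ref{ar}) implies that $\nabla\theta=0$.

Conversely, if $\theta$ is parallel, (\ref{box}) gives $[\Xi,\theta]=-\theta$. Then $\Xi-H$ is parallel and commutes with $\theta$ and $\theta^*$. So it is a trace free endomorphism of the irreducible local system $\V$, hence zero. It follows that $|\theta|^2=\langle\Xi,H\rangle=|H|^2$.
\end{proof}

If $\theta$ is parallel, then $\xi_\V=\sum e_k\otimes\theta_k^*$ is a non-zero holomorphic section of $T\otimes\Hom(E^{0,1},E^{1,0})$ over $U^\circ$.

\begin{lemma}\label{geodesic}
If $\theta$ is parallel and $\xi_\V$ extends to $Y$, then condition b) in Theorem \ref{one} holds.
\end{lemma}
\begin{proof}
Apply Theorem \ref{main} to $\END(\V)$ and $\xi_\V$. By Lemma \ref{equality} one has $h=-\Xi=-H$, hence $j=-\theta$. By Claim \ref{split} the Higgs field vanishes on $T'$ and maps $T_1$ isomorphically onto a direct factor of $\Hom(E^{1,0},E^{0,1})$.

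The period map has differential $\theta$. So it factors through an immersion of $M$ with parallel differential, which sends geodesics to geodesics. As the target is a symmetric space of non-compact type, this immersion is a totally geodesic embedding.
\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
The inequality is part of Lemma \ref{equality}. Condition b) implies a), with $\V'$ the dual of $\V$.

Assume a), and apply Sections \ref{bo} and \ref{un} to $\W=\V\otimes\V'$ and to the given morphism $\xi$. At a point of $U^\circ$ let $b:E^{1,0}\to E^{0,1}$ be one of the maps $(\nabla_l\theta)_i$, or one of the maps $\theta(v)$ with $v\in T'$. Let $b'$ be the corresponding map for $\V'$. The tensors $\xi$ and $u$ are parallel, and $u$ vanishes on $T'$ by (\ref{rel}). In both cases this gives
$$
(b\otimes1+1\otimes b')\,\xi^k=0 .
$$
The two terms lie in different direct factors of $W^{1,1}$, so $(b\otimes1)\xi^k=0$.

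For reasons of bidegree, $b\otimes1$ commutes with the Higgs field of $\W$. Under this Higgs field the $\xi^k$ generate $W_1$, so $b\otimes1$ vanishes on $W_1$. Thus $b$ vanishes on the image of the contraction $\W_1\otimes{\V'}^\vee\to\V$. This image is a non-zero local sub-system, hence equal to $\V$, and $b=0$.

We have shown that $\theta$ is parallel and vanishes on $T'$. Lemma \ref{equality} gives c). Moreover $\xi_\V$ is a parallel section of
$$
T_1\otimes\Hom(E^{0,1},E^{1,0})\cong W_1^{0,2}\otimes\Hom(E^{0,1},E^{1,0}).
$$
It has constant Hodge norm, so it extends to $Y$, and Lemma \ref{geodesic} gives b).

Finally assume c), with $K$ nef and ample with respect to $U$. Then $\theta$ is parallel, and we have to extend $\xi_\V$. Its squared norm for $\omega_S$ and the Hodge metric is at most $C\tr_\omega\omega_S$. This function is integrable for $\omega^n$, by Lemma \ref{stokes} applied to $-t$. Using (\ref{norm}) and Proposition \ref{metric}, a), we find some $N$ with
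$$
\int|\xi_\V|_0^2\;y^{-N}e^{\ell_{B'}}\,dV_S<\infty
$$
for all effective $B'$ such that $K-B'$ is ample.

Let $D$ be a component of $B$. If $D\not\subset S$, we can choose $B'$ not containing $D$. If $D\subset S$, we choose $B'=\epsilon B$ with $\epsilon$ small, which is allowed because $K$ is nef, and we use the pole of $dV_S$ along $D$. In both cases $\xi_\V$ is square integrable for a smooth volume form near a general point of $D$, and so it extends across that point. By Hartogs' theorem it extends to $Y$, and Lemma \ref{geodesic} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{shimura}]
The divisor $K$ is big by \cite{BC}. By \cite{De}, $R^1f_*\C$ is a direct sum of sub-variations which are irreducible as local systems. The unitary ones have zero Higgs field. Let $\V_1,\ldots,\V_s$ be the others, with Higgs fields $\theta^{(1)},\ldots,\theta^{(s)}$.

By the proof of Theorem \ref{one}, each $\theta^{(\iota)}$ is parallel and each $\xi_{\V_\iota}$ extends to $Y$. Apply Theorem \ref{main} to $\bigoplus\END(\V_\iota)$ and to $\xi=\bigoplus\xi_{\V_\iota}$. Then $j=-\bigoplus\theta^{(\iota)}$ is generically injective, since $\varphi$ is generically finite. So $T'=0$ and $\tilde U=M$. The period map to the Siegel space is an immersion with parallel differential, hence a totally geodesic embedding.

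By Moonen's description of totally geodesic subvarieties \cite[Theorem 4.3]{Mo}, its image has the form $M\times\{x\}\subset M\times M''$. Here $M\times M''$ uniformizes a Shimura subvariety, and a subgroup of finite index in the monodromy group acts trivially on $M''$. Moving $x$ deforms the family over the corresponding \'etale covering of $U$. In the rigid case $M''$ is therefore a point, and $\varphi(U)$ is a Shimura subvariety.
\end{proof}

\end{document}
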